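\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[margin=1in]{geometry}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\SL{{\rm SL}}
\def\ep{\epsilon}
\def\M{\mathbb{M}}
\def\E{\mathbb{E}}
\def\U{\mathcal{U}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\pfrac}[2]{\left(\frac{#1}{#2}\right)}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[The exact formula for the smallest parts function]{The rate of convergence of the exact formula for the smallest parts function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ahlgren and Andersen expressed the smallest parts function $\spt(n)$ as a conditionally convergent series of Kloosterman sums. Their estimate for these sums has Kuznetsov's exponent $1/6$, and shows that the error after $N$ terms is $O(N^{-1/3+\ep})$. We lower the exponent $1/6$ to $16/101$ for the Kloosterman sums attached to the eta multiplier, and the error to $O(N^{-69/202+\ep})$. We also obtain a power saving which is uniform in $n$; it shows that $n^{3/2-\delta}$ terms of the series determine $\spt(n)$ when $n$ is large. The main step is an estimate for Weyl sums of quadratic roots in short intervals. It is proved by averaging over many families of lattice lines, so that only lines with factorable modulus need to be treated.
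\end{abstract}

\maketitle

\section{Introduction}

Rademacher's series \cite{Rad} for the partition function is built from the sums
\[
A_c(n):=\sum_{\substack{d\bmod c\\ (d,c)=1}}e^{\pi i s(d,c)}e\left(-\frac{dn}c\right),\qquad e(x):=e^{2\pi i x},
\]
where $s(d,c)$ is the Dedekind sum. The same sums govern Andrews' function $\spt(n)$, the total number of appearances of the smallest part in the partitions of $n$ \cite{Andrews}. Bringmann \cite{Bringmann} found an asymptotic expansion for this function, and Ahlgren and Andersen \cite[Theorem 1]{AA} proved that for $n\geq1$ we have
\begin{equation}\label{eq:exact}
\spt(n)=\frac\pi6(24n-1)^{\frac14}\sum_{c=1}^\infty\frac{A_c(n)}c\left(I_{1/2}-I_{3/2}\right)\pfrac{\lambda_n}{c},\qquad \lambda_n:=\frac\pi6\sqrt{24n-1}.
\end{equation}

Let $\mathcal R(n,N)$ be the error made by keeping only the terms $c\leq N$ in \eqref{eq:exact}. Its size depends on the cancellation in
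\[
{\bf A}_n(x):=\sum_{c\leq x}\frac{A_c(n)}c.
\]
Following Goldfeld and Sarnak \cite{GS}, Ahlgren and Andersen showed that ${\bf A}_n(x)\ll_{n,\ep}x^{1/6+\ep}$ for $n\geq 1$, which gives $\mathcal R(n,N)\ll_{n,\ep}N^{-1/3+\ep}$. Gonz\'alez \cite{Gonzalez} made their estimate explicit. The dependence on $n$ was improved in \cite{AA2,AD,AW} (see \cite{Dunn,Sun} for related uniform bounds), and the work of Andersen and Wu \cite[\S2]{AW} gives
\begin{equation}\label{eq:AW}
{\bf A}_n(x)\ll_\ep\left(x^{\frac16}+n^{\frac29}\right)(nx)^\ep\qquad(n\geq1),
\end{equation}
with a smaller second term when $24n-1$ has a large square factor. It follows that $n^{3/2+\ep}$ terms of \eqref{eq:exact} determine $\spt(n)$ for large $n$. The exponents $1/3$ and $3/2$ both come from the term $x^{1/6}$, which is present in all of these works. We improve both of them.

\begin{theorem}\label{thm:spt}
For each $n\geq1$ and $\ep>0$ we have
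\begin{equation}\label{eq:tail1}
\mathcal R(n,N)\ll_{n,\ep}N^{-\frac13-\frac5{606}+\ep}=N^{-\frac{69}{202}+\ep}.
\end{equation}
Moreover, there is an absolute constant $\delta>0$ such that for $n\geq 1$ and $N\geq\sqrt n$ we have
\begin{equation}\label{eq:tail2}
\mathcal R(n,N)\ll_\ep n^{\frac12}N^{-\frac13-\delta}+n^{\frac{13}{18}+\ep}N^{-\frac12}.
\end{equation}
In particular, if $n$ is sufficiently large and $N\geq n^{\frac32-\delta}$, then $\spt(n)$ is the integer nearest to the part of \eqref{eq:exact} with $c\leq N$.
\end{theorem}

The Kloosterman sums for the multiplier $\chi$ of the Dedekind eta function are
\[
S(m,n,c,\chi):=\sqrt i\sum_{\substack{d\bmod c\\ (d,c)=1}}e^{\pi i s(d,c)}e\pfrac{(m-1)\overline d+(n-1)d}c,
\]
so that $\sqrt i\,A_c(n)=S(1,1-n,c,\chi)$. If $m-1=\frac{k_1(3k_1\pm1)}2$ and $n-1=\frac{k_2(3k_2\pm1)}2$ are both pentagonal, put $C(m,n):=\sqrt i\,(-1)^{k_1+k_2}12\sqrt3/\pi^2$. Otherwise put $C(m,n):=0$. The next result is Theorem~8 of \cite{AA} with $\frac16$ replaced by $\frac{16}{101}=0.1584\ldots$.

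\begin{theorem}\label{thm:kloo}
For $m>0$, $n\in\Z$ and $\ep>0$ we have
\[
\sum_{c\leq x}\frac{S(m,n,c,\chi)}c=C(m,n)\,x^{\frac12}+O_{m,n,\ep}\left(x^{\frac{16}{101}+\ep}\right).
\]
\end{theorem}

A smaller saving holds uniformly.

\begin{theorem}\label{thm:unif}
There is an absolute constant $\delta>0$ such that for all $n\geq1$ and $x\geq1$ we have
\[
{\bf A}_n(x)\ll_\ep x^{\frac16-\delta}+n^{\frac29+\ep}.
\]
\end{theorem}

The exponent $1/6$ first appeared in Kuznetsov's bound \cite{Kuz} for sums of ordinary Kloosterman sums. The obstacle to lowering it is discussed by Sarnak and Tsimerman \cite{ST}; in that setting Sono \cite{Sono} has recently improved the logarithmic factor. The analogue of the Linnik--Selberg conjecture predicts an error $O(x^\ep)$ in Theorem~\ref{thm:kloo}, and hence $\mathcal R(n,N)\ll_{n,\ep}N^{-1/2+\ep}$. We do not prove this. Our method also does not apply to the ordinary Kloosterman sums, since it depends on the evaluation of $S(m,n,c,\chi)$ in terms of roots of quadratic congruences.

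We now describe the method. Spectral theory handles the sum smoothed at scale $x/T$ with an error of about $T^{1/2}$. The exponent $1/6$ results from estimating the remaining $x/T$ terms trivially, so we need cancellation in an interval of length about $x^{2/3}$. (The same length is the limit of the spectral estimates of Bykovskii \cite{Byk} and Hejhal \cite{Hejhal} for Weyl sums of quadratic roots.) As in the work of Hooley \cite{Hooley}, the short sum runs over lattice points in a thin annulus, and on each lattice line it becomes an incomplete Kloosterman sum. These sums are too short for Weil's bound. Heath-Brown's $q$-analogue of van der Corput's method \cite{HB1,HB2} applies, but only to those lines whose modulus factors suitably.

The new point is that each lattice point lies on lines in many directions. We give weight only to the lines with factorable modulus, and show by a variance estimate that these lines cover the annulus almost uniformly. This step is related to Jutila's circle method with overlapping arcs \cite{Jutila}, in which factorable moduli were used by Munshi \cite{Munshi} and Xi \cite{Xi}. In our case the variance has to be estimated over a sparse set of quadratic roots, rather than over the whole circle.

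\section{Preliminaries}

We write $\tau(k)$ for the divisor function and $\widehat f(\alpha)=\int_\R f(y)e(-\alpha y)\,dy$.

\subsection{Weyl sums and quadratic forms}
Let $D\equiv1\pmod{24}$, $\Delta:=|D|$ and $h\geq1$. Let $\omega$ be a function on the $\SL_2(\Z)$-classes of integral binary quadratic forms of discriminant $D$, with $|\omega|\leq1$. For positive $a$ with $6\mid a$ define
\begin{equation}\label{eq:rho}
\rho(a)=\rho_{D,h,\omega}(a):=\sum_{\substack{b\bmod 2a\\ b^2\equiv D\,(4a)}}\pfrac{12}b\,\omega([a,b,*])\,e\pfrac{hb}{2a},
\end{equation}
and put $\rho(a):=0$ if $6\nmid a$. Selberg's formula \cite{Whiteman} is
\begin{equation}\label{eq:selberg}
A_c(n)=\sqrt{c/12}\;\rho_{1-24n,1,1}(6c).
\end{equation}
More generally, write $24m-23=dh^2$ with $d$ squarefree, set $D=d(24n-23)$, and let $\omega_d$ be the genus character attached to $d$. Andersen \cite[Theorem 3]{Andersen} proved that, with a constant $C_m$ depending only on $m$, we have
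\begin{equation}\label{eq:andersen}
S(m,n,c,\chi)=C_m\sqrt c\sum_{l\mid(h,c)}\mu(l)\pfrac dl\rho_{D,h/l,\omega_d}(6c/l).
\end{equation}

For a form $Q$ let $B(v,w):=Q(v+w)-Q(v)-Q(w)$. If $v\in\Z^2$ is primitive and $\det(v,v')=1$, then $Q$ is equivalent to $[Q(v),B(v,v'),Q(v')]$, and $B(v,v')$ is determined by $v$ modulo $2Q(v)$. Let $Q$ run through representatives of the classes (positive definite if $D<0$), and let $v$ run through the primitive vectors with $Q(v)>0$, modulo the group $\Aut(Q)$ of proper automorphs. Then each pair $(a,b\bmod 2a)$ with $a>0$ and $b^2\equiv D\pmod{4a}$ arises exactly once as $(Q(v),B(v,v'))$. Let $F_Q(v)$ be the corresponding term of \eqref{eq:rho}, with $F_Q(v):=0$ if $v$ is imprimitive or $6\nmid Q(v)$. Then
\begin{equation}\label{eq:W}
W(X,Y):=\sum_{X<a\leq X+Y}\rho(a)=\sum_Q\ \sum_{\substack{v\in\Aut(Q)\backslash\Z^2\\ X<Q(v)\leq X+Y}}F_Q(v).
\end{equation}

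\begin{lemma}\label{lem:line}
Suppose that $u,u'\in\Z^2$, that $\det(u,u')=1$ and that $s\geq1$. On the line $v=ru\pm su'$ $(r\in\Z)$ we have, when $Q(v)>0$,
\[
F_Q(v)=f(r)+O\pfrac{h|B(u,v)|}{sQ(v)},
\]
where $f$ has the form
\begin{equation}\label{eq:f}
f(r)={\bf 1}_{(r,s)=1}\,\phi(r)\,e\left(\pm\frac{h\overline r}s\right),\qquad \phi(r+12)=\phi(r),\quad|\phi|\leq1.
\end{equation}
\end{lemma}

\begin{proof}
Put $s_0=\pm s$. If $(r,s)=1$ and $rs'\equiv1\pmod s$, then we may take $v'=(s'v-u)/s_0$. Therefore
\[
\frac{B(v,v')}{2Q(v)}=\frac{s'}{s_0}-\frac{B(u,v)}{2s_0Q(v)}.
\]
The class of $v$ modulo $12$ determines $v'$ modulo $12$ up to a multiple of $v$. So it determines whether $6\mid Q(v)$, and in that case it determines $B(v,v')$ modulo $12$.
\end{proof}

Let $\nu(k)$ count the $b\bmod 2k$ with $b^2\equiv D\pmod{4k}$, and let $k_0$ be the largest integer whose square divides $(k,D)$. Counting roots modulo prime powers gives $\nu(k)\ll\tau(k)k_0$. Sorting by the value of $k_0$, we find for $Z\geq 1$ and any interval $I\subset[1,z]$ that
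\begin{equation}\label{eq:nu}
\sum_{k\in I,\ k_0\leq Z}\nu(k)\ll(z\Delta)^\ep(|I|+Z),\qquad\sum_{k\leq z,\ k_0\geq Z}\nu(k)\ll(z\Delta)^\ep\frac zZ.
\end{equation}

\subsection{Short exponential sums}
For $L\geq1$ let $\beta(s,L)$ be the supremum of $L^{-1}\left|\sum_{r\in I}f(r)\right|$ over all $f$ as in \eqref{eq:f} and all sets $I$ of at most $L$ consecutive integers. The next lemma is a variant of \cite[Theorem 2]{HB2} in which $q_1$ need not be squarefree.

\begin{lemma}\label{lem:vdc}
Let $j\geq1$, and let $s=q_1\cdots q_{j+1}$ with pairwise coprime factors. Suppose that $q_2\cdots q_{j+1}$ is squarefree and prime to $h$. Then
\[
\beta(s,L)\ll_{j,\ep}s^\ep\Bigg(\sum_{i=1}^j\pfrac{q_i}L^{2^{-i}}+\bigg(\frac{q_{j+1}^{1/2}}L+\frac1{q_{j+1}^{1/2}}\bigg)^{2^{-j}}\Bigg).
\]
\end{lemma}

\begin{proof}
Put $m_1=12q_1$, $m_i=q_i$ for $i\geq 2$, and $q=q_{j+1}$. We may assume that $H_i:=\lfloor L/m_i\rfloor\geq1$ for $i\leq j$. By the Chinese remainder theorem we have $f=f_1\cdots f_{j+1}$, where $|f_i|\leq 1$, the function $f_i$ has period $m_i$, and $f_{j+1}(r)={\bf 1}_{(r,q)=1}e(b\overline r/q)$ with $(b,q)=1$.

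Suppose that $|A|,|A'|\leq1$, that $A$ has period $m_i$, and that $A'$ is supported in $I$. Shifting $r$ by multiples of $m_i$ and applying Cauchy's inequality gives
\[
\bigg|\frac1L\sum_rA(r)A'(r)\bigg|^2\ll\frac1{H_i}+\frac1{H_i}\sum_{1\leq l\leq H_i}\bigg|\frac1L\sum_rA'(r+lm_i)\overline{A'(r)}\bigg|.
\]
We use this for $i=1,\dots,j$ in turn. The result is $\beta(s,L)\ll\sum_{i\leq j}H_i^{-2^{-i}}+\Sigma^{2^{-j}}$, where $\Sigma$ is an average over $1\leq l_i\leq H_i$ of expressions
\[
\frac1L\bigg|\sum_{r\in I'}e\pfrac{\pm b\,\mathcal F(r)}q\bigg|,\qquad\mathcal F(r):=\sum_{\sigma\in\{0,1\}^j}\frac{(-1)^{\sigma_1+\dots+\sigma_j}}{r+\sum_i\sigma_il_im_i}.
\]
Here $I'\subset I$ is an interval, and those $r$ for which a denominator is not prime to $q$ are omitted.

Let $p\mid q$ be a prime with $p>j$ and $p\nmid\prod l_im_i$. The residues of $\mathcal F$ modulo $p$ are the coefficients of $\prod_i(1-z^{l_im_i})$ in $\mathbb F_p[z]/(z^p-1)$. This element is non-zero, since $z^p-1=(z-1)^p$ and the product vanishes to order exactly $j$ at $z=1$. So $\mathcal F$ has a simple pole modulo $p$, and Weil's bound shows that the complete sum modulo $p$, with any additive twist, is $O_j(\sqrt p)$. We treat the other primes trivially and complete the sum over $I'$. This bounds it by
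\[
\ll q^\ep\left(Lq^{-\frac12}+q^{\frac12}\right)\prod_i(l_i,q)^{\frac12}.
\]
The average of $(l_i,q)$ is at most $\tau(q)$, and the lemma follows.
\end{proof}

\subsection{Spectral estimates}\label{sec:spectral}
We quote two results. First, for $m>0$ and $n\in\Z$, the series $Z_{m,n}(w):=\sum_{c}S(m,n,c,\chi)c^{-2w}$ continues to $\re w>\frac12$ with at most a simple pole at $w=\frac34$. For $\frac12+\ep\leq\re w\leq2$ and $|\im w|\geq1$ it satisfies
\begin{equation}\label{eq:Z}
Z_{m,n}(w)\ll_{m,n,\ep}|w|^{\frac12}.
\end{equation}
See \cite{GS}, \cite{Pribitkin} and \cite[\S\S6--7]{AA}. The pole accounts for the main term in \cite[Theorem 8]{AA}, which states that
\begin{equation}\label{eq:old}
{\bf S}(x):=\sum_{c\leq x}\frac{S(m,n,c,\chi)}c=C(m,n)x^{\frac12}+O_{m,n,\ep}\big(x^{\frac16+\ep}\big).
\end{equation}

Second, suppose that $n\geq1$. By \cite[Theorem 4.1 and Corollary 5.3]{AA2} there are spectral parameters $r_j>1$ and coefficients $a_j(n)$ such that for $\varphi\in C_c^\infty(0,\infty)$ we have
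\begin{equation}\label{eq:kuz}
\sum_{c\geq1}\frac{A_c(n)}c\varphi\pfrac{\lambda_n}c=\sum_ja_j(n)\check\varphi(r_j),\qquad\check\varphi(r):=\cosh(\pi r)\int_0^\infty K_{2ir}(y)\varphi(y)\frac{dy}y.
\end{equation}
Andersen and Wu \cite[\S2]{AW} show that for $V\geq1$ we have
\begin{equation}\label{eq:mean}
\begin{aligned}
\sum_{r_j\leq V}|a_j(n)|&\ll_\ep V^{\frac34}\left(V^{\frac54}+\min\big(n^{\frac14},V^{\frac54}n^{\frac16}\big)\right)(nV)^\ep\\
&\ll\left(V^2+n^{\frac15}V^{\frac32}\right)(nV)^\ep.
\end{aligned}
\end{equation}

\section{Proof of Theorem \ref{thm:spt}}

We assume Theorems~\ref{thm:kloo} and~\ref{thm:unif}, whose proofs occupy the rest of the paper. Let $\mathcal I(y):=(I_{1/2}-I_{3/2})(\lambda_n/y)$. For $y\geq\sqrt n$, the power series for the Bessel functions give $\mathcal I(y)\ll n^{1/4}y^{-1/2}$ and $\mathcal I'(y)\ll n^{1/4}y^{-3/2}$. By \eqref{eq:exact} and partial summation we have, for $N\geq\sqrt n$,
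\[
\mathcal R(n,N)\ll n^{\frac12}\left(\frac{|{\bf A}_n(N)|}{N^{1/2}}+\int_N^\infty\frac{|{\bf A}_n(y)|}{y^{3/2}}\,dy\right).
\]
Since $C(1,1-n)=0$ for $n\geq1$, Theorem~\ref{thm:kloo} gives \eqref{eq:tail1}. Theorem~\ref{thm:unif} gives \eqref{eq:tail2}. We may suppose that $\delta\leq\frac1{100}$. Then for small $\ep$ the right side of \eqref{eq:tail2} tends to zero as $n\to\infty$, uniformly for $N\geq n^{3/2-\delta}$. \qed

\section{Averaging over directions}\label{sec:avg}

In this section we reduce the estimation of $W(X,Y)$ to two mean values. Throughout this section and the next, $h$ is fixed, $X$ is large, and we are in one of two situations:
\begin{itemize}
\item $D<0$ and $\Delta\leq X^{5/6}$, and implied constants are independent of $D$; or
\item $D>0$ is fixed, and implied constants may depend on $D$.
\end{itemize}
We fix a small $\ep>0$ and write $A\lesssim B$ for $A\ll_\ep X^{O(\ep)}B$.

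Let $T$ and $K$ be fixed positive powers of $X$ with $X^{1/4}\leq T\leq X^{1/3}$, and let $0\leq Y\leq X/T$. Define
\begin{equation}\label{eq:param}
R:=\pfrac{2X}{\sqrt\Delta}^{\frac12},\qquad L:=\frac R{KT^{3/4}},\qquad S:=KRT^{\frac14}=K^2TL,\qquad J:=\sqrt{\Delta T}.
\end{equation}
We assume that $L\geq K$, and note that $JK^2L^2=2X/T$. We will cut the region in \eqref{eq:W} into about $J$ cells, each with about $K^2L^2$ points. In each cell we use about $K^2$ directions. The lines will contain $O(L)$ points and will have modulus of size $S$.

\subsection{Cells}
For each $Q$ choose coordinates $(v_1,v_2)$ on $\R^2$, by a substitution of determinant $1$, in which $Q(v)=\frac{\sqrt\Delta}2(v_1^2\pm v_2^2)$. Up to sign, a vector with $Q(v)>0$ is a positive multiple of $(\cos\theta,\sin\theta)$ if $D<0$, and of $(\cosh\theta,\sinh\theta)$ if $D>0$. The automorphs act on $\theta$ by translation. So in \eqref{eq:W} the angle $\theta$ runs over an interval of length $\pi$ if $D<0$, over an interval of fixed length if $D>0$ is not a square, and over $\R$ if $D$ is a square. In the last case let $W^*(X,Y)$ be the part of \eqref{eq:W} with $|\theta|\leq\frac14\log T$. In the other cases let $W^*:=W$.

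Cut the range of $\theta$ into intervals of length $T^{-1/2}$, the last of which may be shorter. This divides the region of summation for $W^*$ into \emph{cells} $\Omega$. The number of classes is $\lesssim\sqrt\Delta$, so the number of cells is $\lesssim J$. For each cell we change coordinates by a circular or hyperbolic rotation so that its interval starts at $\theta=0$. In these coordinates we define
\[
\|v\|:=\max\big(T^{\frac14}|v_1|,\ T^{-\frac14}|v_2|\big),\qquad v_\Omega:=(R,0).
\]
The unit ball has area $4$, and the lattice $\Z^2$ has covolume $1$. For $v\in\Omega$ we have $v_1=R+O(R/T)$ and $v_2\ll RT^{-1/2}$, so that $\|v-v_\Omega\|\ll KL$.

\begin{lemma}\label{lem:pairs}
Let $y>0$ and $k\geq1$. The number of pairs $(\Omega,u)$ with $u$ primitive, $\|u\|\leq y$ and $|Q(u)|=k$ is zero if $k>y^2J$, and is $O\big(\nu(k)\,y\sqrt{J/k}\big)$ otherwise.
\end{lemma}

\begin{proof}
The first claim holds since $|Q(u)|\leq J\|u\|^2$. There are at most $2\nu(k)$ pairs $(Q,u)$ with $|Q(u)|=k$ modulo automorphs. Fix one of them. Instead of moving $u$ by automorphs we may move the cells, and any interval of length $T^{-1/2}$ contains the initial angles of $O(1)$ of the resulting cells.

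Put $\varrho=(2k/\sqrt\Delta)^{1/2}$. In the coordinates with initial angle $\theta$, the number $|u_1|/\varrho$ equals $|\sin(\theta-\theta_u)|$, $|\sinh(\theta-\theta_u)|$ or $\cosh(\theta-\theta_u)$, for a fixed $\theta_u$. Thus $|u_1|\leq yT^{-1/4}$ confines $\theta$ (modulo $\pi$ if $D<0$) to an interval of length $O(yT^{-1/4}/\varrho)$. This leaves $O(1+yT^{1/4}/\varrho)=O(y\sqrt{J/k})$ cells.
\end{proof}

Let $y_\Omega\leq 1$ be the least norm of a non-zero lattice vector. The cell $\Omega$ contains $O(K^2L^2+KL/y_\Omega)$ lattice points. We call it \emph{good} if $y_\Omega\geq K^{-1/2}$.

If $D$ is a square and $u\neq0$ is a lattice vector with $Q(u)=0$, then $|u_1|\gg T^{-1/4}$ in the coordinates of each cell, by the restriction on $\theta$. So $\|u\|\gg1$. Hence for $y\leq K^{-1/2}$, Lemma~\ref{lem:pairs} and \eqref{eq:nu} show in all cases that the number of cells with $y_\Omega\leq y$ is $\lesssim y^2J$. Summing over dyadic $y$, we find that the cells which are not good contribute
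\begin{equation}\label{eq:bad}
\lesssim J\left(KL^2+K^{\frac12}L\right)\ll\frac X{TK}
\end{equation}
to $W^*$. The good cells contain $\lesssim X/T$ lattice points in all.

\subsection{Directions}
For a good cell let $\U=\U_\Omega$ be the set of primitive vectors $u$ with
\[
|u_1|\leq KT^{-\frac14},\qquad KT^{\frac14}\leq u_2\leq2KT^{\frac14}.
\]
The number of lattice points of this rectangle which are divisible by $l$ is $2K^2/l^2+O(1+K/(ly_\Omega))$, and is zero if $l>2K/y_\Omega$. By M\"obius inversion we have
\[
|\U|=\frac{2K^2}{\zeta(2)}+O\big(K^{\frac32}\log K\big)\asymp K^2.
\]
Each $u\in\U$ satisfies $K\leq\|u\|\leq2K$. For distinct $u,u'\in\U$ we have $1\leq|\det(u,u')|\leq4K^2$, and given $u$ and $\det(u,u')$ there are $O(1)$ choices for $u'$.

Define $\ell_u(v):=\det(v,u)=u_2v_1-u_1v_2$, and set
\[
H:=X^\ep S/T=X^\ep K^2L,\qquad s_k:=2\sqrt{Xk/\Delta}.
\]
For $u\in\U$, the integer $k=|Q(u)|=\frac{\sqrt\Delta}2u_2^2(1+O(1/T))$ lies in $[\frac13K^2J,3K^2J]$, and we have $Ru_2=s_k+O(S/T)$. Therefore
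\begin{equation}\label{eq:sk}
|\ell_u(v)-s_k|\leq H\qquad\text{if}\quad\|v-v_\Omega\|\leq X^{\ep/2}KL.
\end{equation}
By Lemma~\ref{lem:pairs}, each $k$ arises from $O(\nu(k))$ pairs $(\Omega,u)$. This leads us to define, for $f\geq0$, the mean values
\[
\M(f):=\frac1{K^2JH}\sum_{\frac13K^2J\leq k\leq3K^2J}\nu(k)\sum_{|s-s_k|\leq H}f(s),\qquad\E(f):=\frac1S\sum_{S/2\leq s\leq3S}f(s).
\]
We have $\M(1)\lesssim1$. Each $s$ which appears in $\M$ lies in $[S/2,3S]$, and the $k$ for which it appears lie in an interval of length $O(K^2JH/S)$. So for $Z\geq1$, \eqref{eq:nu} gives
\begin{equation}\label{eq:ME}
\M(f)\lesssim\left(1+\frac{ZT}{K^2J}\right)\E(f)+\frac1Z\max_{S/2\leq s\leq3S}f(s).
\end{equation}
The last term may be omitted if $Z=\sqrt\Delta$, since we always have $k_0\leq\sqrt\Delta$.

\subsection{Weights}
Fix $j$. Suppose that the intervals $(P_i,2P_i]$, $1\leq i\leq j$, are disjoint, that $P_i\geq4K^2$, and that $P:=P_1\cdots P_j\leq X$. For $s\in\Z$ define
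\[
g(s):=\prod_{i=1}^j\bigg(\sum_{P_i<p\leq2P_i}\frac1p\bigg)^{-1}\#\{p\in(P_i,2P_i]:p\mid s\}=\sum_{d\mid s}\alpha_d,
\]
where $p$ denotes a prime. The coefficients $\alpha_d\lesssim1$ are supported on squarefree $d\asymp P$ with no prime factor up to $4K^2$, and $\sum_d\alpha_d/d=1$. We have $g(s)\lesssim1$ for $0<|s|\leq X^2$, and $g(s)\lesssim X$ for all $s$.

Fix a real even Schwartz function $\psi$ such that $\widehat\psi$ is $1$ on $[-1,1]$ and is supported in $[-2,2]$. By Poisson summation, the function
\begin{equation}\label{eq:Psi}
\Psi(\alpha):=\frac1L\sum_{l\in\Z}\psi\pfrac lLe(l\alpha)=\sum_{l\in\Z}\widehat\psi\big(L(l-\alpha)\big)
\end{equation}
is bounded, equals $1$ for $|\alpha|\leq1/L$, and vanishes unless $\alpha$ is within $2/L$ of an integer. For $1\leq t\leq4K^2$ put
\[
G_t(s):=\frac1L\sum_{l\in\Z}\psi\pfrac lL\big(g(s+tl)-1\big).
\]
Since $tL\leq4S/T$, we have $G_t(s)\lesssim1$ for $S/2\leq s\leq3S$. We abbreviate $\beta(s)=\beta(s,L)$.

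\begin{proposition}\label{prop:avg}
With this notation we have
\[
W^*(X,Y)\lesssim\frac XT\left(\frac1K+\M(g\beta)+\max_{1\leq t\leq4K^2}\M(G_t^2)^{\frac12}\right).
\]
\end{proposition}

\begin{proof}
By \eqref{eq:bad} we need only consider good cells. Put $\widetilde g=g-1$. Their contribution is $\Sigma_1-\Sigma_2$, where
\[
\Sigma_1:=\sum_\Omega\frac1{|\U|}\sum_{u\in\U}\sum_{v\in\Omega}F_Q(v)g(\ell_u(v)),\qquad
\Sigma_2:=\sum_\Omega\frac1{|\U|}\sum_{v\in\Omega}F_Q(v)\sum_{u\in\U}\widetilde g(\ell_u(v)).
\]

In $\Sigma_1$ we group the points according to $s=\ell_u(v)$. Since $\Omega$ is the part of a convex sector on which $X<Q\leq X+Y$, each line meets it in at most two segments. These contain $O(L)$ lattice points, because $\|u\|\geq K$. On them we have $B(u,v)\ll\sqrt\Delta\,KRT^{-1/4}$ and $s\asymp S$, so the error in Lemma~\ref{lem:line} is $O(R^{-2})=O(1/K)$. The sum of $F_Q$ along the line is thus $O(L(\beta(s)+1/K))$. Using \eqref{eq:sk} and $JHL\lesssim X/T$, we obtain
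\[
\Sigma_1\lesssim\frac XT\left(\M(g\beta)+\frac1K\right).
\]

To treat $\Sigma_2$, choose a Schwartz function $\Phi_0\geq0$ which is at least $1$ on a sufficiently long fixed interval centered at $0$, and with $\widehat\Phi_0$ supported in $[-\frac14,\frac14]$. Then
\[
\Phi(v)=\Phi_\Omega(v):=\Phi_0\pfrac{T^{1/4}(v_1-R)}{KL}\Phi_0\pfrac{T^{-1/4}v_2}{KL}
\]
is at least $1$ on $\Omega$. By Cauchy's inequality we have
\begin{equation}\label{eq:V}
\Sigma_2\lesssim\frac1{K^2}\pfrac XT^{\frac12}\mathcal V^{\frac12},\qquad\mathcal V:=\sum_\Omega\sum_{u,u'\in\U}\sum_{v\in\Z^2}\Phi(v)\,\widetilde g(\ell_u(v))\,\widetilde g(\ell_{u'}(v)).
\end{equation}
The function $\Phi$ decays rapidly outside the ball in \eqref{eq:sk}, and each line in direction $u$ has $\lesssim L$ lattice points in this ball. So for any function $0\leq f\ll X^3$ on $\Z$ we have
\begin{equation}\label{eq:transfer}
\sum_\Omega\sum_{u\in\U}\sum_{v\in\Z^2}\Phi(v)f(\ell_u(v))\lesssim\frac{K^2X}T\,\M(f)+1.
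\end{equation}
In particular the terms $u=u'$ contribute $\lesssim K^2X/T$ to $\mathcal V$.

Suppose that $u\neq u'$, and let $t=|\det(u,u')|$. Since $\|u\|\leq2K$, the Fourier transform of $z\mapsto\Phi(v+zu)$ is supported in $[-1/L,1/L]$. By \eqref{eq:Psi} it follows that
\[
\Phi(v)=\frac1L\sum_{l\in\Z}\psi\pfrac lL\Phi(v+lu).
\]
Translation by $lu$ fixes $\ell_u$ and changes $\ell_{u'}$ by $\pm tl$. We may therefore replace $\widetilde g(\ell_{u'}(v))$ by $G_t(\ell_{u'}(v))$ without changing the sum over $v$ in \eqref{eq:V}. The same argument with $u'$ in place of $u$ then gives
\begin{align*}
\sum_v\Phi(v)\,\widetilde g(\ell_u(v))\,\widetilde g(\ell_{u'}(v))&=\sum_v\Phi(v)\,G_t(\ell_u(v))\,G_t(\ell_{u'}(v))\\
&\leq\frac12\sum_v\Phi(v)\left(G_t(\ell_u(v))^2+G_t(\ell_{u'}(v))^2\right).
\end{align*}
Given $t$ and one of the two vectors, there are $O(1)$ choices for the other. Applying \eqref{eq:transfer} for each $t$, we find that
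\[
\mathcal V\lesssim\frac{K^2X}T\left(1+K^2\max_t\M(G_t^2)\right).
\]
Together with \eqref{eq:V}, this completes the proof.
\end{proof}

\section{Weyl sums in short intervals}

We now choose the weight $g$. A choice with two prime factors suffices when $\Delta$ is not too large.

\begin{lemma}\label{lem:two}
Suppose that
\begin{equation}\label{eq:hyp}
K^{16}T\ll L^3,\qquad K^2T^{\frac12}\ll L,\qquad K^9\ll L\ll T.
\end{equation}
Then $W^*(X,Y)\lesssim X/(TK)$.
\end{lemma}

\begin{proof}
Take $j=2$, $P_2=K^4(T/L)^{1/2}$ and $P_1=K^2P_2$. From \eqref{eq:param} and \eqref{eq:hyp} we have
\[
K^4\ll P_2\ll\frac L{K^4},\qquad P_1\ll\frac L{K^2},\qquad\frac SP=\frac{L^2}{K^8},\qquad\frac{P^2}S\ll K^2.
\]
By Proposition~\ref{prop:avg} it is enough to show that $\M(g\beta)\lesssim K^{-1}$ and $\M(G_t^2)\lesssim K^{-2}$.

Let $s^\sharp$ be the product of the prime powers $p^a\,\|\,s$ with $a\geq2$. We claim that if $S/2\leq s\leq 3S$ and $g(s)\neq0$, then
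\begin{equation}\label{eq:beta}
\beta(s)\lesssim\min\big(1,\sqrt{s^\sharp}/K\big).
\end{equation}
We may assume that $s^\sharp<K^2$. There are primes $p_i\in(P_i,2P_i]$ which divide $s$, and each divides it exactly once. Let $q_1$ be the largest divisor of $s$ composed of primes dividing $hp_1s^\sharp$, let $q_2=p_2$, and let $q_3=s/(q_1q_2)$. Then
\[
q_1\ll\frac{s^\sharp L}{K^2},\qquad q_2\ll\frac L{K^4},\qquad K^8\ll\frac{L^2}{K^{10}}\ll q_3\ll\frac{L^2}{K^8},
\]
and \eqref{eq:beta} follows from Lemma~\ref{lem:vdc}.

We sum \eqref{eq:beta} over an interval of length $2H\geq K^3$ inside $[S/2,3S]$. The terms with $s^\sharp\leq K^3$ contribute $\ll(H/K)\sum w^{-1/2}\lesssim H/K$, where $w$ runs over powerful numbers up to $K^3$. If $s^\sharp>K^3$, then $s=a^2b$ with $b$ squarefree and $a>K$. The number of such $s$ with $a\leq S^{1/3}$ is $O(H/K+S^{1/3})$. If $a>S^{1/3}$ then $b\ll S^{1/3}$, and each $b$ gives $O(1+H/(Kb))$ values of $a$. Since $S^{1/3}\ll L\leq H/K$ by \eqref{eq:hyp}, the total is $\lesssim H/K$. Thus $\M(g\beta)\lesssim1/K$.

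Next, detecting divisibility with additive characters gives
\[
G_t(s)=\sum_{d>1}\gamma_d\sum_{\substack{b\bmod d\\ (b,d)=1}}\Psi\pfrac{tb}de\pfrac{bs}d,\qquad\gamma_d:=\sum_{d\mid d'}\frac{\alpha_{d'}}{d'}\lesssim\frac1d.
\]
If $\gamma_d\neq0$, then $d\ll P$ and $(d,t)=1$. So $tb\not\equiv0\pmod d$, and $\Psi(tb/d)\neq0$ for at most $4d/L$ values of $b$. The large sieve \cite[Theorem 7.7]{IK} gives
\[
\E(G_t^2)\lesssim\left(1+\frac{P^2}S\right)\sum_{d\ll P}\frac1{dL}\lesssim\frac{K^2}L.
\]
From \eqref{eq:ME} with $Z=\sqrt\Delta$ and \eqref{eq:hyp} we conclude that
\[
\M(G_t^2)\lesssim\left(1+\frac{T^{1/2}}{K^2}\right)\frac{K^2}L\ll\frac1{K^2}.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:fixed}
Fix $D$, $h$ and $\omega$. There is a constant $C$, which is zero unless $D$ is a square, such that for $0\leq Y\leq X^{69/101}$ and any $\ep>0$ we have
\[
W(X,Y)=CY+O\left(X^{\frac{133}{202}+\ep}\right).
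\]
\end{proposition}

\begin{proof}
Take $T=X^{32/101}$ and $K=X^{5/202}$, so that $L\asymp X^{24/101}$. Then \eqref{eq:hyp} holds, and Lemma~\ref{lem:two} gives $W^*(X,Y)\lesssim X^{133/202}$.

Suppose that $D$ is a square. It remains to treat, for each $Q$, the points with $\theta>\frac14\log T$; those with $\theta<-\frac14\log T$ are symmetric. We use the original coordinates for $Q$. Let $u$ be the primitive lattice vector on the ray $v_1=v_2>0$, and group the points by $s=|\det(u,v)|=u_1(v_1-v_2)$. We have
\[
s=C_1Q(v)^{\frac12}e^{-\theta},\qquad Q(v+u)-Q(v)=B(u,v)=s\sqrt D,
\]
with a constant $C_1>0$. Put $s_*=C_1X^{1/2}T^{-1/4}\asymp X^{85/202}$. If $s\leq s_*$, then the variable $r$ of Lemma~\ref{lem:line} runs over an interval of length $Y/(s\sqrt D)$. If $s_*<s\leq2s_*$ it runs over an interval of at most this length, and larger $s$ do not occur. The error in Lemma~\ref{lem:line} is $O(1/X)$ at each point.

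Expanding $\phi$ in additive characters, we see that each discrete Fourier coefficient of the function \eqref{eq:f} modulo $12s$ is a bounded combination of ordinary Kloosterman sums modulo $s$ with one entry equal to $\pm h$. By Weil's bound and completion, its sum over an interval $I$ is $\mathfrak m_s|I|+O(s^{1/2+\ep})$. Here its mean value $\mathfrak m_s\ll s^{-1/2+\ep}$ is independent of $X$. The points in question therefore contribute
\[
Y\sum_{s\geq1}\frac{\mathfrak m_s}{s\sqrt D}+O\left(Ys_*^{-\frac12+\ep}+s_*^{\frac32+\ep}\right),
\]
and the error is $O(X^{133/202})$.
\end{proof}

When $\Delta$ is large the lines are much shorter, and we use a weight with more prime factors.

\begin{proposition}\label{prop:unif}
Let $h=1$. There is an absolute constant $\kappa>0$ such that for $D<0$, $\Delta\leq X^{5/6}$ and $0\leq Y\leq X^{2/3+\kappa}$ we have
\[
W(X,Y)\ll_\ep X^{\frac23-\kappa+\ep}.
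\]
\end{proposition}

\begin{proof}
Let $\kappa$ be small, and take $T=X^{1/3-\kappa}$ and $K=X^{2\kappa}$. We must show that $W(X,Y)\lesssim X/(TK)$. We have
\[
L\asymp X^{\frac14-\frac{5\kappa}4}\Delta^{-\frac14},\qquad S\asymp X^{\frac7{12}+\frac{7\kappa}4}\Delta^{-\frac14}.
\]
If $\Delta\leq X^{1/3-19\kappa}$, then \eqref{eq:hyp} holds and Lemma~\ref{lem:two} applies. So assume that $\Delta>X^{1/3-19\kappa}$. Then
\[
L\geq X^{\frac1{25}},\qquad X^{\frac38}\ll S\ll X^{\frac12+7\kappa},\qquad T/J\leq X^{9\kappa}.
\]
Put $M=X^{1/100}$, $j=20$ and $P_i=2^i(S/M)^{1/20}$. Then $X^{1/60}\leq P_i\leq X^{1/40}$ and $P\asymp S/M$.

If $s\asymp S$ and $g(s)\neq0$, then $s=q_1q_2\cdots q_{21}$, where $q_{i+1}\in(P_i,2P_i]$ is prime and $q_1\ll M$. These factors are pairwise coprime, and Lemma~\ref{lem:vdc} gives $\beta(s)\lesssim X^{-2^{-20}/120}$. Thus $\M(g\beta)\lesssim1/K$ if $\kappa$ is small enough. We will show that
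\begin{equation}\label{eq:EG}
\E(G_t^2)\lesssim t^4X^{-10^{-8}}.
\end{equation}
Then \eqref{eq:ME} with $Z=K^2$ gives $\M(G_t^2)\lesssim X^{9\kappa}K^8X^{-10^{-8}}+K^{-2}$. This is $O(K^{-2})$ for small $\kappa$, and the result follows from Proposition~\ref{prop:avg}.

To prove \eqref{eq:EG}, fix a residue $a\bmod t$. For $(b,t)=1$ define $a_b\in[1,t]$ by $ba_b\equiv a\pmod t$. In terms of the Hurwitz zeta function we have
\[
\mathcal D(w):=\sum_{\substack{l\geq1\\ l\equiv a\,(t)}}\frac{g(l)}{l^w}=\sum_{\substack{b\bmod t\\ (b,t)=1}}t^{-w}\zeta\left(w,\frac{a_b}t\right)\sum_{d\equiv b\,(t)}\frac{\alpha_d}{d^w}.
\]
The only pole is at $w=1$, with residue $1/t$. Ford \cite[Theorem 1]{Ford} proved that
\[
\zeta(\sigma+iy,z)-z^{-\sigma-iy}\ll|y|^{4.45(1-\sigma)^{3/2}}\log^{2/3}|y|\qquad\left(0<z\leq1,\ \tfrac12\leq\sigma\leq1,\ |y|\geq3\right).
\]
We take $\sigma=1-10^{-6}$, so that $t^{-w}\zeta(w,a_b/t)\ll(1+|y|)^{(1-\sigma)/200}$ for $w=\sigma+iy$. Put $U=X^\ep S/L$, and note that $U\ll P\leq X$. The mean value theorem for Dirichlet polynomials \cite[Theorem 9.1]{IK} gives
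\begin{equation}\label{eq:MV}
\int_{-U}^U|\mathcal D(\sigma+iy)|^2\,dy\lesssim t^2X^{\frac{1-\sigma}{100}}P^{2-2\sigma}.
\end{equation}

Let $\psi_1$ be a smooth truncation of $\psi$ which is supported in $[-X^\ep,X^\ep]$ and agrees with $\psi$ on $[-\frac12X^\ep,\frac12X^\ep]$. Suppose that $s\equiv a\pmod t$ and $S/2\leq s\leq3S$. Since $\Psi(0)=1$, Mellin inversion gives
\[
G_t(s)+1=\frac1{2\pi i}\int_{(2)}\mathcal D(w)\left(\frac1L\int_0^\infty\psi_1\pfrac{z-s}{tL}z^{w-1}\,dz\right)dw+O(X^{-10}).
\]
We move the contour to $\re w=\sigma$. The residue at $w=1$ is $1+O(X^{-10})$, and repeated integration by parts in $z$ shows that the range $|\im w|>U$ contributes $O(X^{-10})$. Therefore
\[
G_t(s)\ll\frac{S^{\sigma-1}}L\int_{|z-s|\leq X^\ep tL}\left|\int_{-U}^U\mathcal D(\sigma+iy)z^{iy}\,dy\right|dz+X^{-10}.
\]
We square, apply Cauchy's inequality, and sum over $s\equiv a\pmod t$. Each $z$ occurs for $\lesssim L$ values of $s$, so Plancherel's theorem in the variable $\log z$ gives
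\[
\sum_{\substack{S/2\leq s\leq3S\\ s\equiv a\,(t)}}G_t(s)^2\lesssim tS^{2\sigma-1}\int_{-U}^U|\mathcal D(\sigma+iy)|^2\,dy+1.
\]
Summing over $a$ and using \eqref{eq:MV}, we obtain $\E(G_t^2)\lesssim t^4X^{(1-\sigma)/100}M^{2\sigma-2}$, which is \eqref{eq:EG}.
\end{proof}

\section{Sums of Kloosterman sums}

It remains to combine the estimates for short sums with those of Section~\ref{sec:spectral}.

\begin{proof}[Proof of Theorem \ref{thm:kloo}]
Let $T=x^{32/101}$ and $0\leq y\leq x/T$. We use \eqref{eq:andersen} and apply Proposition~\ref{prop:fixed} to $O(1)$ intervals. This gives a constant $C$, depending on $m$ and $n$, with
\[
\sum_{x<c\leq x+y}\frac{S(m,n,c,\chi)}{\sqrt c}=Cy+O\big(x^{\frac{133}{202}+\ep}\big).
\]
By partial summation we have
\begin{equation}\label{eq:short}
{\bf S}(x+y)-{\bf S}(x)=2C\left(\sqrt{x+y}-\sqrt x\right)+O\big(x^{\frac{16}{101}+\ep}\big).
\end{equation}
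Adding $O(T)$ such relations gives ${\bf S}(2x)-{\bf S}(x)=2C(\sqrt{2x}-\sqrt x)+O(x^{48/101+\ep})$. Comparison with \eqref{eq:old} shows that $2C=C(m,n)$.

Let $E(x):={\bf S}(x)-C(m,n)\sqrt x$, and fix a smooth function $\varpi\geq0$ which is supported in $[0,\frac12]$ and has integral $1$. By \eqref{eq:short} we have
\[
E(x)=\int E(xe^{z/T})\varpi(z)\,dz+O\big(x^{\frac{16}{101}+\ep}\big).
\]
On the other hand, Mellin inversion gives
\[
\int{\bf S}(xe^{z/T})\varpi(z)\,dz=\frac1{2\pi i}\int_{(2)}Z_{m,n}\pfrac{1+w}2\frac{x^w}w\left(\int\varpi(z)e^{wz/T}\,dz\right)dw.
\]
The inner integral on the right is $O_A((1+|w|/T)^{-A})$ for every $A$. We move the contour to $\re w=\ep$. The residue at $w=\frac12$ is $C(m,n)\int(xe^{z/T})^{1/2}\varpi(z)\,dz$, and by \eqref{eq:Z} the new integral is $O(x^\ep T^{1/2})$. Since $T^{1/2}=x^{16/101}$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unif}]
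By \eqref{eq:AW} we have ${\bf A}_n(x)\ll n^{2/9+\ep}$ when $x\ll n^{5/4}$. By a dyadic decomposition, it is therefore enough to show that
\begin{equation}\label{eq:dyadic}
{\bf A}_n(2x)-{\bf A}_n(x)\ll x^{\frac16-\frac\kappa3}
\end{equation}
when $x$ is large and $x\geq n^{5/4}$. Here $\kappa\leq\frac1{100}$ is as in Proposition~\ref{prop:unif}.

Let $T=x^{1/3-\kappa}$. Choose a smooth function $w$ which equals $1$ on $[x,2x]$, is supported in $[x-x/T,2x+x/T]$, and satisfies $w^{(i)}\ll(T/x)^i$ for $0\leq i\leq2$. We have $24n-1\leq X^{5/6}$ for $X\geq3x$. So \eqref{eq:selberg}, Proposition~\ref{prop:unif} and partial summation give
\[
{\bf A}_n(2x)-{\bf A}_n(x)=\sum_c\frac{A_c(n)}cw(c)+O\big(x^{\frac16-\kappa+\ep}\big).
\]

We apply \eqref{eq:kuz} with $\varphi(y)=w(\lambda_n/y)$, which is supported in $(0,1]$. For $0<y\leq1$ and $r\geq1$, the power series for $I_{\pm2ir}$ and Stirling's formula show that
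\[
\cosh(\pi r)K_{2ir}(y)=r^{-\frac12}\sum_\pm y^{\pm2ir}k_\pm(y,r),\qquad(y\,\partial_y)^lk_\pm\ll1\quad(l=0,1,2).
\]
Integrating by parts once or twice, we obtain $\check\varphi(r)\ll r^{-3/2}\min(1,T/r)$. We divide the spectral sum into dyadic ranges and use \eqref{eq:mean} to find that
\[
\sum_c\frac{A_c(n)}cw(c)\ll\big(T^{\frac12}+n^{\frac15}\big)x^\ep\ll\big(x^{\frac16-\frac\kappa2}+x^{\frac4{25}}\big)x^\ep.
\]
This proves \eqref{eq:dyadic}, and the theorem holds with $\delta=\kappa/3$.
\end{proof}

\end{document}
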